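# The equivalence of $\widehat{HF}$ and $\widehat{ECH}$ via nice Heegaard diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Colin, Ghiggini and Honda that $\widehat{HF}(-M)\simeq\widehat{ECH}(M,\xi)$, compatibly with Spin$^c$-structures and contact invariants. Starting from an open book, we build a Reeb flow whose closed orbits are cyclic words in the intersection points of a nice Heegaard diagram. A dimension count then shows that its ECH complex retracts onto the Heegaard Floer complex.

## 1. Introduction and main results

Heegaard Floer homology [OS] is built from a Heegaard diagram, and embedded contact homology (ECH) [Hu] from the closed orbits of a Reeb flow. Colin, Ghiggini and Honda [CGH1, CGH2] identified their hat versions by counting holomorphic curves in two open-closed cobordisms and proving that the resulting maps are mutually inverse. A second route between the two theories combines the work of Taubes [Ta] with that of Kutluhan, Lee and Taubes [KLT]. Each requires several hundred pages of analysis designed for the comparison.

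The proof given here introduces no new moduli spaces, and hence no compactness or gluing theorems. Beyond the definition of ECH, the only property of holomorphic curves that we use directly is positivity of intersections. *All coefficients are in $\mathbb F=\mathbb Z/2\mathbb Z$.*

### 1.1. Some background

We rely on the foundations of sutured ECH, on the Sarkar–Wang description of $\widehat{HF}$, and on a bound for the dimension of the sutured ECH of a handlebody. The bound comes from Seiberg–Witten theory, which [CGH1] also needs for the invariance of ECH. None of the results we use compares Heegaard Floer homology with another theory.

Several ideas are borrowed.

- Drilling vertical arcs out of a Heegaard splitting is due to Li and Ye [LY]. Proposition 3.1.1 is the monopole version of an instanton computation of Baldwin, Li and Ye [BLY].
- Reeb orbits after surgery were described as words of chords by Bourgeois, Ekholm and Eliashberg [BEE]. Our surgery model, and the use of holomorphic planes over the regions of a Lagrangian projection, follow Avdek [Av].
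- The recent preprints [BLSY, Ji, X] compare instanton homology with Heegaard Floer homology. We have not been able to consult their full texts and use none of their results. They may share the scheme of drilling a diagram and then recovering its polygons one at a time, and we claim no priority for that scheme.

ECH is well suited to such a scheme because the filtration, the integer grading, the homology classes and the contact class are all visible on the chain level. From gauge theory we need only an inequality between total dimensions.

### 1.2. Main result

Let $M$ be a closed, connected, oriented $3$-manifold, let $(S,h)$ be an open book for $M$ with connected binding, and let $\xi$ be the supported contact structure. We regard Spin$^c$-structures on $\pm M$ as homology classes of nowhere vanishing vector fields. Thus $\mathfrak s_\xi$ is the class of a Reeb field, and $PD(A)$ acts using the orientation of $M$.

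**Theorem 1.2.1** (Colin–Ghiggini–Honda). *For every $A\in H_1(M;\mathbb Z)$ there is an isomorphism*
$$\widehat{HF}(-M,\mathfrak s_\xi+PD(A))\xrightarrow{\ \sim\ }\widehat{ECH}(M,\xi,A),$$
*constructed from $(S,h)$. For $A=0$ it takes the Heegaard Floer contact invariant of $\xi$ to the ECH contact invariant of $\xi$.*

As in [CGH1], the isomorphism depends on auxiliary choices. We do not claim that it equals the open-closed map defined there.

### 1.3. Outline of proof

We choose a nice Heegaard diagram adapted to $(S,h)$. Its part on one page is the Lagrangian projection of a Legendrian link, and contact $(+1)$-surgery on this link gives a sutured contact manifold $X$ with $ECH(X)\simeq\widehat{ECH}(M)$. Each Heegaard Floer generator determines an orbit set of $X$, and each holomorphic curve determines a nonnegative domain in the diagram.

Forbidding the curves to cross some regions amounts to puncturing the diagram there. We apply the dimension bound twice.

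1. When all regions are punctured, it forces the orbit sets which are not Heegaard Floer generators to cancel.
2. When all regions outside one empty bigon or rectangle are punctured, it forces that polygon to contribute to the differential.

No other domain contributes, because the ECH index equals the Maslov index.

### 1.4. Organization of the paper

Section 2 states the results that we quote. Section 3 proves the dimension bound. Section 4 constructs the Reeb flow and Section 5 computes its ECH index. Section 6 defines the chain map and proves Theorem 1.2.1.

## 2. Review of the three Floer homologies

### 2.1. Sutured ECH

Let $(N,\Gamma,\lambda)$ be a nondegenerate sutured contact manifold [CGHH]. As in [CGHH, Section 4], we pass freely between sutured and convex boundaries. The complex $ECC(N)$ is generated by orbit sets in which hyperbolic orbits have multiplicity one. Its differential lowers the action. It counts curves of ECH index $I=1$ in the symplectization of the completion of $N$, for a generic tailored almost complex structure.

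The index $I(Z)$ is defined for relative classes $Z\in H_2(N,\gamma,\gamma')$, where $\partial Z=\gamma-\gamma'$, and is additive. When all multiplicities are one,
$$I(Z)=c_\tau(Z)+Q_\tau(Z)+CZ_\tau(\gamma)-CZ_\tau(\gamma')\tag{2.1.1}$$
for any framing $\tau$ of the orbits; see [Hu].

Write $M(1)$ for the complement of a Darboux ball in $(M,\xi)$.

**Theorem 2.1.1.** *The following isomorphisms respect homology classes of orbit sets.*

1. [KS, Theorem 1.2], [CGH0, Theorem 10.2.2]. *Up to isomorphism, the pair $(ECH(N),[\varnothing])$ is independent of the almost complex structure and of the adapted contact form for a given isotopy class of contact structures.*
2. [CGHH, Section 9], [KS, Section 2.2]. *This pair is unchanged by attaching contact $1$-handles.*
3. [CGH0, Theorem 10.3.1]. *$\widehat{ECH}(M,\xi,A)\simeq ECH(M(1),\xi,A)$. In this description the contact invariant is $[\varnothing]$.*

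### 2.2. Sutured monopole Floer homology

For a balanced sutured manifold, $SHM(N,\Gamma)$ is the monopole Floer homology of a closure of $N$, in the Spin$^c$-structures which are extremal on the closed-up surface $R_+$ [KM].

**Theorem 2.2.1.**

1. [KM]. *If $(N,\Gamma)$ is a product, then $\dim SHM(N,\Gamma)=1$.*
2. [KM]. *If $R_+$ or $R_-$ is compressible, then $SHM(N,\Gamma)=0$.*
3. [BS, Theorem 5.2]. *If $\Gamma,\Gamma',\Gamma''$ form a bypass triple, then*
$$\dim SHM(N,\Gamma)\le\dim SHM(N,\Gamma')+\dim SHM(N,\Gamma'').$$

Part (2) is the adjunction inequality. In (3), $\Gamma$ meets a disk of $\partial N$ in three parallel arcs, and $\Gamma',\Gamma''$ are obtained by rotating the disk through $\pm\pi/3$. The exact triangle behind (3) is stated in [BS] with local coefficients. Its proof exhibits three closures as a surgery triad, so it also holds over $\mathbb F$ by [KMOS, Theorem 2.4].

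**Theorem 2.2.2** ([CGH3, Theorem 1.6]). *For every sutured contact manifold, $ECH(N,\Gamma,\xi)\simeq SHM(-N,-\Gamma)$ as vector spaces.*

*Remark 2.2.3.* The paper [CGH3] also contains results on Heegaard Floer homology which depend on Theorem 1.2.1. Theorem 2.2.2 is not one of them. It is deduced from Taubes' isomorphism and from [CGH3, Theorem 3.2], which computes the ECH of the closure using an explicit Reeb field. We use only the inequality $\dim ECH\le\dim SHM$, and only for handlebodies.

### 2.3. The Heegaard diagram of an open book

If $S$ is a disk, both groups in Theorem 1.2.1 are one-dimensional and generated by the contact invariants. Assume that it is not.

Let $\mathbf a=\{a_1,\dots,a_k\}$ be a basis of arcs for $S$. Move the endpoints of $a_i$ slightly in the positive direction of $\partial S$, and let $b_i$ be the image of the resulting arc under $h$. We assume that $\mathbf a$ and $\mathbf b$ are transverse, and set $P=\mathbf a\cap\mathbf b$.

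Attach $k$ bands to $S$, the $i$th one at the ends of $a_i$ and $b_i$, to obtain a surface $\Sigma$. Close up $a_i$ and $b_i$ to curves $\alpha_i$ and $\beta_i$ which cross once in that band, at a point $c_i$. This is a sutured Heegaard diagram for $M(1)$. Capping $\partial\Sigma$ by a disk containing the basepoint gives the weakly admissible diagram for $-M$ of Honda, Kazez and Matić [HKM1]. We denote its complex by $(\widehat{CF},\widehat\partial)$.

The generator $\mathbf c=\{c_1,\dots,c_k\}$ represents the contact invariant [HKM1, Theorem 3.1]. By [OS, Lemma 2.19], a generator $\mathbf x$ has Spin$^c$-structure
$$\mathfrak s(\mathbf x)=\mathfrak s_\xi+PD(A_{\mathbf x}).\tag{2.3.1}$$
Here $A_{\mathbf x}$ is the class of the gradient lines through $\mathbf x$ minus those through $\mathbf c$, all oriented from the $\boldsymbol\beta$-handlebody to the $\boldsymbol\alpha$-handlebody.

*We always orient $\Sigma$ like the page $S$.* Let $\mathcal R$ be the set of components of $\Sigma-\boldsymbol\alpha-\boldsymbol\beta$ which do not meet $\partial\Sigma$. A *domain* is an integer combination $D=\sum_{R\in\mathcal R}n_RR$.

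At a point $p\in P\cup\mathbf c$, the two quadrants swept out by turning $\boldsymbol\alpha$ counterclockwise to $\boldsymbol\beta$ are called *positive*, and the other two *negative*. At $c_i$ the positive quadrants meet $\partial\Sigma$. Let $n_p(D)$ be the average of the four multiplicities at $p$. Let $\kappa_p(D)$ be the sum of the positive ones minus the sum of the negative ones.

Identifying a generator with its indicator function, $D$ goes *from $\mathbf x$ to $\mathbf y$* if $\kappa_p(D)=\mathbf x(p)-\mathbf y(p)$ for all $p$. Its Maslov index is then
$$\mu(D)=e(D)+n_{\mathbf x}(D)+n_{\mathbf y}(D),$$
where $e$ is the Euler measure and $n_{\mathbf x}=\sum_{p\in\mathbf x}n_p$ [Li]. We call $D$ an *empty polygon* if it is an embedded bigon or rectangle with convex corners, containing no other point of $\mathbf x\cup\mathbf y$.

**Theorem 2.3.1.**

1. [Pl]. *After an isotopy of $h$ relative to $\partial S$, the diagram is nice: every $R\in\mathcal R$ is a bigon or a square.*
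2. [SW, Theorems 3.3 and 3.4], [OSS, Proposition 6.10]. *In a nice diagram, the nonnegative domains with $\mu=1$ are exactly the empty polygons, and $\widehat\partial$ counts each of them once.*

*We fix a nice diagram for the rest of the paper.*

## 3. A dimension bound

### 3.1. Full diagrams

A balanced sutured Heegaard diagram [Ju] is *full* if every component of the complement of its curves meets the boundary of the surface.

**Proposition 3.1.1.** *Suppose that $(N,\Gamma)$ is connected and has a full diagram with $n$ generators. Then $N$ is a handlebody, and $\dim ECH(N,\Gamma,\xi')\le n$ for every adapted contact structure $\xi'$.*

*Proof.* By Theorem 2.2.2 it suffices to bound $\dim SHM$. Orientations play no role in the argument.

**Step 1** (Decomposition into balls). Let $\Sigma_0$ be the union of thin annuli around the curves. By fullness, we can push disjoint fingers from the boundary of the Heegaard surface up to every corner of $\Sigma_0$, and up to every component of $\partial\Sigma_0$ without corners. Now cut along the arcs of $\partial\Sigma_0$ between the fingertips. This shows that $(N,\Gamma)$ is obtained from a product and from the sutured manifold $N_0$ with diagram $\Sigma_0$ by attaching product $1$-handles along the sutures.

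The manifold $N_0$ is a union of balls $D^2\times[-1,1]$, one thickened compressing disk for each curve. The rim $\partial D^2\times[-1,1]$ of a ball is the annulus around its curve. The balls are glued along the squares $\square_p$ in which the annuli overlap, and the suture is $\partial\Sigma_0$. In particular $N$ is a handlebody. Each $\square_p$ is a properly embedded disk whose boundary crosses $\Gamma$ at its four corners.

**Step 2** (Bypasses). Apply Theorem 2.2.1(3) along an arc of $\partial\square_p$ containing three corners. After an isotopy, each of the two new sutures meets $\partial\square_p$ twice, so that $\square_p$ becomes a product disk.

Cutting along this disk joins the four loose ends of the suture by one pair of opposite sides of $\square_p$ on the $\alpha$-ball, and by the other pair on the $\beta$-ball. For one of the two new sutures, the chosen sides run along both rims. For the other they run across both rims, and we then say that $p$ is *used*.

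Doing this at every intersection point gives
$$\dim SHM(N,\Gamma)\le\sum_{\mathbf w}\dim SHM(N,\Gamma_{\mathbf w}),$$
where $\mathbf w$, the set of used points, ranges over all sets of intersection points.

**Step 3** (Counting). Cut $(N,\Gamma_{\mathbf w})$ along all the product disks. A ball with $u$ used points has two sutures if $u=0$, and $u$ sutures otherwise.

If $\mathbf w$ is a generator, every ball has one suture, so $(N,\Gamma_{\mathbf w})$ is a product. Otherwise some ball has at least two sutures, so one of its $R_\pm$ contains an essential curve. This curve bounds a disk in the ball. It remains essential in $R_\pm(\Gamma_{\mathbf w})$, which is assembled by gluing along arcs. The bound now follows from Theorem 2.2.1(1) and (2). ∎

## 4. Adapting a Reeb flow to the Heegaard diagram

### 4.1. The Legendrian link

Choose a point $z_R\in R\cap\operatorname{int}(S)$ for each $R\in\mathcal R$, and a Liouville form $\eta$ on $S$. After adding an exact form, we may assume that $\eta=u\,d\phi$ near each $z_R$, where $(\sqrt{2u},\phi)$ are polar coordinates.

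Let $\widehat S$ be the completion of $S$, with $\eta=\rho\,d\vartheta$ on the end $[1,\infty)\times\partial S$, and let $\mathsf v$ be its Liouville field. Extend $\mathbf a$ and $\mathbf b$ radially. We equip $\widehat S\times\mathbb R$ with the contact form $dt+\eta$ and write $\pi$ for the projection to $\widehat S$.

Each endpoint of $a_i$ is followed on $\partial S$ by a short interval $\sigma$ which ends at an endpoint of $b_i$. Choose functions $f_\pm$ on $\widehat S$ such that
$$(df_++\eta)|_{\mathbf a}=0,\qquad(df_-+\eta)|_{\mathbf b}=0.$$
We take them to be independent of $\rho$ on the end, and constant near each $[1,\infty)\times\sigma$. After adding a large constant to $f_+$ and subtracting one from $f_-$, the following hold:

- $f_-<0<f_+$;
- the contact vector field $t\partial_t+\mathsf v$ is transverse to both graphs;
- $\rho_\sigma:=(f_+-f_-)|_\sigma\big/\int_\sigma d\vartheta>1$ for each $\sigma$.

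Let $S'\supset S$ be bounded by a graph $\rho=\rho(\vartheta)$ which equals $\rho_\sigma$ near each $\sigma$, and set
$$H=\{(z,t)\mid z\in S',\ f_-(z)\le t\le f_+(z)\}.$$
This is the standard product handlebody over $S$. Its boundary is convex, with dividing set $\{t=0\}$.

Over each $\sigma$, a leaf $dt=-\rho_\sigma d\vartheta$ of the vertical boundary joins the graph of $f_+|_{a_i}$ to the graph of $f_-|_{b_i}$. After rounding corners, these arcs form a Legendrian knot $\Lambda_i\subset\partial H$. Let $\Lambda=\bigcup_i\Lambda_i$.

The double points of $\pi(\Lambda)$ are the points of $P$. The bounded components of $\widehat S-\pi(\Lambda)$ correspond to the elements of $\mathcal R$, and we identify the two. Over $p\in P$ there is a Reeb chord of length $\ell_p>0$, going from the $\mathbf b$-strand up to the $\mathbf a$-strand.

The oriented boundary of a region passes from $\mathbf b$ to $\mathbf a$ at its positive corners. Since $\eta=-dt$ along $\Lambda$, Stokes' theorem gives
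$$\int_Dd\eta=\sum_{p\in P}\kappa_p(D)\,\ell_p\qquad\text{for every domain }D.\tag{4.1.1}$$

Take $W=\{\rho\le\rho_0\}$ with $\rho_0$ large, and then take $T$ large. Let $X$ be the result of contact $(+1)$-surgery on $\Lambda\subset W\times[-T,T]$.

**Lemma 4.1.1.** *$X$ is obtained from $M(1)$ by attaching $k$ contact $1$-handles.*

*Proof.* Attaching contact $2$-handles to $H$ along $\Lambda$ gives the contact manifold of the partial open book defined by restricting $h$ to a neighborhood of $\mathbf a$. This manifold is $M(1)$; see [HKM2].

Contact $(+1)$-surgery on a copy of an attaching curve pushed into an invariant collar has the same effect as attaching the contact $2$-handle and then a contact $1$-handle [BS, Section 4.2]. The flow of $t\partial_t+\mathsf v$ exhibits $W\times[-T,T]$ as the union of $H$ and an invariant collar, so $\Lambda$ is such a pushed-in copy. ∎

### 4.2. The Reeb orbits

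Near $\Lambda_i$ choose coordinates $(r,q,s)$, with $q\in\mathbb R/\mathbb Z$ and $|s|\le s_0$, such that
$$dt+\eta=ds+r\,dq,\qquad\Lambda_i=\{r=s=0\}.$$
Then $\partial_s=\partial_t$, and $(r,q)$ are oriented local coordinates on $\widehat S$. We arrange that the $a_i$-half of $\Lambda_i$ is $-\frac12<q<0$ and the $b_i$-half is $0<q<\frac12$.

Fix a smooth function $\theta_1$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$, and whose derivative is even and is positive on $(-1,1)$. For small $\varepsilon>0$ put $\theta(r)=\theta_1(r/\varepsilon)$.

Following [Av], we perform the surgery by cutting along the *ribbon* $\{s=0,\ |r|\le\varepsilon\}$. The point $(r,q)$ of the lower side is glued to the point $(r,q')$ of the upper side, where
$$q'=q+\theta(r).$$
We have $r\,dq'=r\,dq+dG$ for $G(r)=\int_{-\varepsilon}^rw\,\theta'(w)\,dw$. This function is supported in $[-\varepsilon,\varepsilon]$ and satisfies $|G|\le\varepsilon$.

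Below the ribbon we add $d(\chi(s)G)$ to the contact form, where $\chi=0$ near $-s_0$ and $\chi=1$ near $0$. For small $\varepsilon$ this defines a contact form on $X$. *Its Reeb trajectories go vertically upward, and are shifted by $\theta$ whenever they cross a ribbon.*

A *cyclic word* is a cyclic sequence $p_1,\dots,p_n$ in $P$ such that, for each $j$, there is an $i$ with $p_j\in a_i$ and $p_{j+1}\in b_i$. A closed orbit must cross ribbons, and it can pass from one crossing to the next only near a chord. It therefore determines a cyclic word.

**Lemma 4.2.1.** *For small $\varepsilon$, each cyclic word comes from exactly one, possibly multiply covered, closed orbit. This orbit is hyperbolic. Its unstable line satisfies $dr\ne0$ at each ribbon and lies in the positive quadrants along each chord.*

*Proof.* Let $r_j$ be the $r$-coordinate at the ribbon between $p_j$ and $p_{j+1}$. Near a double point, the $r$-coordinates of the two branches are coordinates on $\widehat S$. The $q$-coordinates are smooth functions of them, independent of $\varepsilon$. An orbit with the given word is thus a solution in $[-\varepsilon,\varepsilon]^n$ of
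$$\theta(r_j)=q'_j(r_j,r_{j+1})-q_j(r_{j-1},r_j),\qquad j\in\mathbb Z/n.$$
The right-hand side stays in a fixed compact subset of $(0,1)$. Applying $\theta^{-1}=\varepsilon\theta_1^{-1}$ turns the system into a fixed point equation on the cube. Its Lipschitz constant in the sup norm is $O(\varepsilon)$, independently of $n$. Hence there is a unique solution.

At the solution, $\theta'(r_j)$ is at least a fixed positive multiple of $1/\varepsilon$. If a solution of the linearized equations satisfies $|dr_{j-1}|\le|dr_j|\neq0$, then
$$dq'_j/dr_j=\theta'(r_j)+O(1)\gg0,\qquad\text{so that}\qquad|dr_j|\le O(\varepsilon)\,|dr_{j+1}|.$$
The linearized return map therefore sends a closed interval of lines into its interior. So it is hyperbolic, with unstable line in that interval.

This line has $dr_j\ne0$. The inequality $dq'_j/dr_j\gg0$ says that along the next chord it is a small clockwise rotation of the direction of $\mathbf b$. Hence it lies in the positive quadrants. ∎

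For an orbit set $\gamma$, let $m_p(\gamma)$ be the number of times it follows the chord over $p$.

Let $\mathbf x$ be a Heegaard Floer generator. If $c_i\notin\mathbf x$, then $a_i$ and $b_i$ each contain one point of $\mathbf x$, and otherwise neither contains any. So $\mathbf x\cap P$ splits in exactly one way into cyclic words, and we obtain:

**Corollary 4.2.2.** *For each generator $\mathbf x$ there is a unique orbit set $\gamma_{\mathbf x}$ with $m_p(\gamma_{\mathbf x})=\mathbf x(p)$ for all $p\in P$. It crosses each ribbon at most once, and $\gamma_{\mathbf c}=\varnothing$.*

### 4.3. Domains of holomorphic curves

If $z\in\widehat S$ is not in the projection of a ribbon, the line $L_z=\{z\}\times\mathbb R$ is a Reeb trajectory of the completion of $X$. For $Z\in H_2(X,\gamma,\gamma')$, the number $Z\cdot L_z$ depends only on the region containing $z$, and vanishes for the unbounded region. Define
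$$D(Z)=\sum_{R\in\mathcal R}(Z\cdot L_{z_R})\,R.$$

The planes $\mathbb R\times L_z$ are holomorphic. By positivity of intersections, a holomorphic curve in the class $Z$ has $D(Z)\ge0$, and it misses $\mathbb R\times L_z$ whenever $Z\cdot L_z=0$. The differential of $C=ECC(X)$ therefore splits as
$$\partial=\sum_{D\ge0}\partial_D.$$

For $\mathcal U\subset\mathcal R$, let $\partial^{\mathcal U}$ be the sum of those $\partial_D$ with $D$ supported in $\mathcal U$. Let $\Sigma_{\mathcal U}$ be obtained from $\Sigma$ by removing a small disk around $z_R$ for each $R\notin\mathcal U$, and attaching $k$ bands to $\partial\Sigma$, one for each $1$-handle of Lemma 4.1.1.

**Lemma 4.3.1.** *$(C,\partial^{\mathcal U})$ is the ECH complex of a sutured contact manifold $X_{\mathcal U}$ with Heegaard diagram $(\Sigma_{\mathcal U},\boldsymbol\alpha,\boldsymbol\beta)$, up to orientation.*

*Proof.* For each $R\notin\mathcal U$, replace the disk $\{0\le u\le u_0\}$ around $z_R$ by the annulus $\{-1\le u\le u_0\}$, with the same form $u\,d\phi$. The Liouville field $u\partial_u$ points outward along $u=-1$, so we obtain a Liouville domain $W_{\mathcal U}$.

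Let $X_{\mathcal U}$ be the result of the same surgery on $\Lambda\subset W_{\mathcal U}\times[-T,T]$. It has the same closed orbits as $X$. As in Lemma 4.1.1, it is built from the product over the punctured page by attaching $2$-handles along $\Lambda$ and then $k$ product $1$-handles. It therefore has the stated diagram.

Choose a tailored almost complex structure for $X_{\mathcal U}$ which agrees with that of $X$ away from the new annuli. A vertical line over an annulus can be moved to infinity through vertical lines, so no holomorphic curve passes over an annulus. In $X$, a curve avoids the removed disks exactly when its domain is supported in $\mathcal U$.

The curves of $X_{\mathcal U}$ are thus exactly these curves of $X$. The two almost complex structures agree near them, so genericity is inherited as well. ∎

**Lemma 4.3.2.** *Let $Z\in H_2(X,\gamma,\gamma')$.*

1. *$\kappa_p(D(Z))=m_p(\gamma)-m_p(\gamma')$ for every $p\in P$.*
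2. *If $\gamma=\gamma_{\mathbf x}$ and $\gamma'=\gamma_{\mathbf y}$, then $D(Z)$ goes from $\mathbf x$ to $\mathbf y$.*
3. *$Z$ is determined by $\gamma$, $\gamma'$ and $D(Z)$.*

*Proof.* (1) Take a small square around $p$ at height $t=0$, with one corner in each quadrant. Extend the two sides which pass under $\mathbf a$ vertically downward, and the two sides which pass over $\mathbf b$ vertically upward. Call the resulting surface $\Theta_p$.

Its walls consist of half-trajectories which escape to infinity, so $\gamma\cdot\Theta_p=m_p(\gamma)$. Its boundary consists of four vertical lines, oriented upward in the positive quadrants and downward in the negative ones. The claim is now the identity $\partial Z\cdot\Theta_p=Z\cdot\partial\Theta_p$.

(2) Both $\kappa_p(D(Z))$ and $\mathbf x(p)-\mathbf y(p)$ sum to zero over $p\in\alpha_i$. By (1) they agree for $p\ne c_i$, so they also agree at $c_i$.

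(3) A class in $H_2(X)$ which has zero intersection with every $L_{z_R}$ comes from the complement of these lines, which is homotopy equivalent to $X_\varnothing$. The diagram $\Sigma_\varnothing$ is full, so $X_\varnothing$ is a handlebody and the class vanishes. ∎

## 5. The ECH index

### 5.1. Comparison with the Maslov index

**Proposition 5.1.1.** *For generators $\mathbf x,\mathbf y$ and $Z\in H_2(X,\gamma_{\mathbf x},\gamma_{\mathbf y})$, we have $I(Z)=\mu(D(Z))$. Moreover, $[\gamma_{\mathbf x}]=A_{\mathbf x}$ in $H_1(M)\subset H_1(X)$.*

*Proof.* Write $D=D(Z)=\sum n_RR$. Frame each orbit by its unstable line $\tau$. For a negative hyperbolic orbit this is a half-integer framing. Each term of (2.1.1) is an affine function of the framings, so the formula remains valid for $\tau$. The Conley–Zehnder terms vanish, and $I(Z)=c_\tau(Z)+Q_\tau(Z)$.

**Step 1** (The Chern class). Choose a line field $\mathcal L$ near $\pi(\Lambda)$ which is transverse to each branch and lies in the positive quadrants at each double point. Extend it over $\widehat S$ with isolated singularities, and lift it to the contact planes.

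The lift is discontinuous across the ribbons. However, it satisfies $dr\ne0$ on both sides, and this contractible condition is preserved by the gluing. We use it to make the lift continuous. By Lemma 4.2.1 the result is homotopic to $\tau$ along the orbits. Its singular set consists of vertical lines, so
$$c_\tau(Z)=\sum_Rn_R\operatorname{ind}(\mathcal L,R),$$
where $\operatorname{ind}(\mathcal L,R)\in\frac12\mathbb Z$ is the total index of $\mathcal L$ in $R$.

Suppose that $R$ has $\nu$ negative corners in $P$ and, viewed in $\Sigma$, has $\nu'$ corners in $\mathbf c$. After the corners in $P$ are rounded, $\mathcal L$ is transverse to $\partial R$ except for one exterior tangency at each negative corner. The Poincaré–Hopf theorem gives $\operatorname{ind}(\mathcal L,R)=\chi(R)-\nu/2$.

Positive and negative corners alternate around $R\subset\Sigma$, and those in $\mathbf c$ are negative. Hence $e(R)=\chi(R)-(\nu+\nu')/2$. Summing over the regions,
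$$c_\tau(Z)=e(D)+2n_{\mathbf c}(D).\tag{5.1.1}$$

**Step 2** (A surface carrying the orbits). In the $i$th ribbon consider the arc $q=-\theta(r)/2$, on which $q'=\theta(r)/2$. Let $\Delta_i$ be the disk swept out by flowing this arc through $|s|\le s_0$.

The boundary of $\Delta_i$ runs under the $a_i$-half of $\Lambda_i$, over the $b_i$-half, and along the inner side of the two turns. So it is the pushoff of $\Lambda_i$ into $H$, and $\Delta_i$ is the core of the $i$th $2$-handle. Thus
$$M(1)=H_0\cup\bigcup_i\big(\Delta_i\times[-1,1]\big)\subset X,$$
where $H_0$ is a slightly shrunken copy of $H$.

Join the disks $\Delta_i$ by a thin band along each chord, whose horizontal direction turns from $\mathbf b$ to $\mathbf a$ through the positive quadrants. Call the resulting, possibly nonorientable, surface $F$.

The orbit set $\gamma_{\mathbf x}$ crosses the $i$th ribbon at most once, at a point with $(q,q')\in(-\frac12,0)\times(0,\frac12)$. Slide this point to the line $q=-q'$, keeping the curve monotone in $s$. This isotopes $\gamma_{\mathbf x}$ to an embedded multicurve on $F$ without crossing any $L_{z_R}$. The horizontal direction of $\Delta_i$ satisfies $dr\ne0$, so Lemma 4.2.1 shows that $\tau$ becomes the surface framing.

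The new multicurve crosses the page at the points of $\mathbf x\cap P$ and returns through the $2$-handles with $c_i\notin\mathbf x$. This is the cycle defining $A_{\mathbf x}$, which proves the second assertion.

Move $\gamma_{\mathbf y}$ onto $F$ in the same way. The number $Q_\tau$ is defined in $[-1,1]\times X$, with the two links at opposite ends, so these independent isotopies do not change it.

**Step 3** (The intersection form). For disjoint framed links we have $Q_\tau(Z)=Z\cdot(\gamma_{\mathbf x}^\tau+\gamma_{\mathbf y}^\tau)$, where the superscript denotes the framed pushoff. Let $\widetilde\gamma$ denote the double pushoff of $\gamma\subset F$ in both normal directions. We claim that
$$2Q_\tau(Z)=Z\cdot(\widetilde\gamma_{\mathbf x}+\widetilde\gamma_{\mathbf y}).$$

To see this, make the two multicurves transverse on $F$ and separate them very slightly at each crossing. In passing from the framed pushoffs to the normal ones, one copy of $\gamma_{\mathbf x}$ moves through $\gamma_{\mathbf y}$, and one copy of $\gamma_{\mathbf y}$ moves through $\gamma_{\mathbf x}$, by the same crossing change. Since $\partial Z=\gamma_{\mathbf x}-\gamma_{\mathbf y}$, the two contributions cancel.

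By Lemma 4.1.1 we may represent $Z$ in the interior of $M(1)$. Push the parts of $\widetilde\gamma_{\mathbf x}$ parallel to $\Delta_i$ into $\Delta_i\times\{\pm1\}\subset\partial M(1)$. What remains, for each $p\in\mathbf x\cap P$, is a pair of vertical arcs crossing $H_0$ in the two negative quadrants at $p$. The same holds for $\mathbf y$.

The multiplicities of these two quadrants add up to $2n_p(D)-\kappa_p(D)/2$. Since $(\mathbf x(p)+\mathbf y(p))\kappa_p(D)=\kappa_p(D)$, we obtain
$$Q_\tau(Z)=\sum_{p\in P}(\mathbf x(p)+\mathbf y(p))\,n_p(D)-\frac14\sum_{p\in P}\kappa_p(D).$$

The positive quadrants at $c_i$ have multiplicity zero, so $\kappa_{c_i}(D)=-4n_{c_i}(D)$. This has two consequences. First, $\sum_{p\in P}\kappa_p(D)=4n_{\mathbf c}(D)$. Second, $n_{c_i}(D)$ vanishes unless $c_i$ belongs to exactly one of $\mathbf x$ and $\mathbf y$, so the first sum equals $n_{\mathbf x}(D)+n_{\mathbf y}(D)-n_{\mathbf c}(D)$. Therefore
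$$Q_\tau(Z)=n_{\mathbf x}(D)+n_{\mathbf y}(D)-2n_{\mathbf c}(D).\tag{5.1.2}$$
Adding (5.1.1) and (5.1.2) gives $I(Z)=\mu(D)$. ∎

## 6. The chain map from $\widehat{HF}$ to $\widehat{ECH}$

### 6.1. Definition of $\Phi$

Write $C=V\oplus B$, where $V$ is spanned by the $\gamma_{\mathbf x}$ and $B$ by the remaining ECH generators. We identify $V$ with the vector space $\widehat{CF}$ via $\mathbf x\mapsto\gamma_{\mathbf x}$.

**Lemma 6.1.1.** *The differential $\partial_0=\partial^\varnothing$ vanishes on $V$ and preserves $B$, and $(B,\partial_0)$ is acyclic.*

*Proof.* By Lemma 4.3.2(1), $\partial_0$ preserves every $m_p$. It also lowers the action, so the first two claims follow from Corollary 4.2.2.

The diagram $\Sigma_\varnothing$ is full. Lemma 4.3.1 and Proposition 3.1.1 therefore give
$$\dim V+\dim H_*(B,\partial_0)=\dim ECH(X_\varnothing)\le\dim V.\qquad∎$$

Call two orbit sets equivalent if they are joined by a class $Z$ with $D(Z)=0$. By Lemma 4.3.2(3) this class is unique. Hence $I$ defines a relative $\mathbb Z$-grading on each equivalence class, in which $\partial_0$ has degree $-1$.

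On the span of each equivalence class in $B$, choose a map $K$ of degree $+1$ with $\partial_0K+K\partial_0=\mathrm{id}$ and $K^2=0$. Set $K=0$ on $V$. Let $\partial_+=\partial-\partial_0$, let $\mathrm{pr}:C\to V$ be the projection, and define
$$\Phi=\sum_{j\ge0}(K\partial_+)^j:V\to C,\qquad d=\mathrm{pr}\circ\partial_+\circ\Phi:V\to V.$$

To see that the sum is finite, consider the length $\sum_pm_p(\gamma)\ell_p$ of an orbit set. It takes finitely many values below any bound and is preserved by $K$. By (4.1.1) and Lemma 4.3.2(1), $\partial_+$ strictly lowers it. Thus $K\partial_+$ is locally nilpotent.

The homological perturbation lemma [Cr] now says that $d^2=0$ and that
$$\Phi:(V,d)\to(C,\partial)$$
is a chain homotopy equivalence. By construction, $\Phi$ preserves homology classes of orbit sets. Since $\partial\varnothing=0$, we have $\Phi(\mathbf c)=\varnothing$.

Expanding $\partial_+$ and adding up domains gives a decomposition $d=\sum_Dd_D$ over nonzero domains $D\ge0$.

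**Lemma 6.1.2.**

1. *If $\langle d_D\mathbf x,\mathbf y\rangle\ne0$, then $D$ is an empty polygon from $\mathbf x$ to $\mathbf y$.*
2. *Let $d^{\mathcal U}$ be the sum of those $d_D$ with $D$ supported in $\mathcal U$. Then $H_*(V,d^{\mathcal U})\simeq ECH(X_{\mathcal U})$.*

*Proof.* (1) A contributing term has $j+1$ factors $\partial_+$ and $j$ factors $K$. It therefore yields a class $Z\in H_2(X,\gamma_{\mathbf x},\gamma_{\mathbf y})$ with $D(Z)=D$ and $I(Z)=1$. By Proposition 5.1.1, $\mu(D)=1$, and Theorem 2.3.1(2) applies.

(2) A sum of nonnegative domains is supported in $\mathcal U$ if and only if each summand is. Hence the perturbation lemma, applied to $\partial^{\mathcal U}$ with the same $K$, produces $d^{\mathcal U}$. Now use Lemma 4.3.1. ∎

### 6.2. Counting empty polygons

**Proposition 6.2.1.** *If $E$ is an empty polygon from $\mathbf x$ to $\mathbf y$, then $\langle d_E\mathbf x,\mathbf y\rangle=1$.*

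*Proof.* Let $\mathcal U$ be the set of regions in $E$. The components of $\boldsymbol\alpha\cap E$ and of $\boldsymbol\beta\cap E$ are arcs, which we call *strands*.

If $E$ is a rectangle, then $e(E)=0$, so all its regions are squares. Giving them the unit Euclidean metric makes $E$ a Euclidean rectangle. Its strands thus form a grid, in which each $\alpha$-strand meets each $\beta$-strand once.

Call a generator *inert* if it has no point in $E$, or if $E$ is a rectangle and it has exactly one point in $E$.

**Step 1** (Splitting the complex). Suppose that two generators are joined by a domain supported in $E$. Then they agree outside $E$ and occupy the same strands. They also determine the domain, since $E$ contains no closed $\alpha$- or $\beta$-curve.

It follows that no nonzero domain supported in $E$ starts or ends at an inert generator.

The strands occupied by $\mathbf x$ are the sides of $E$, and these meet only at the corners. So $E$ itself is the only nonzero domain of this kind which joins $\mathbf x$ or $\mathbf y$ to any generator, up to sign.

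Consequently $(V,d^{\mathcal U})$ has a one-dimensional direct summand for each inert generator, and a further direct summand spanned by $\mathbf x$ and $\mathbf y$. We must show that the latter is acyclic. By Lemma 6.1.2(2) and Proposition 3.1.1, *it suffices to find a full diagram for $X_{\mathcal U}$ whose generators correspond to the inert ones.*

We modify $\Sigma_{\mathcal U}$ inside a disk $E'$ slightly larger than $E$. Every region outside $E$ already meets $\partial\Sigma_{\mathcal U}$. The new diagram will therefore be full provided every region in the modified part reaches $\partial E'$.

**Step 2** (Bigons). Extend the strands to $E'$. All the $\alpha$-strands end on the half of $\partial E'$ next to the $\beta$-side of $E$, and all the $\beta$-strands end on the other half.

Isotope each family into a collar of its own half. This removes all intersection points in $E'$. The resulting diagram is full, and its generators are exactly the inert ones.

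**Step 3** (Rectangles). Draw the $\alpha$-strands horizontally. Attach a tube to $E'$, with its feet above all the $\alpha$-strands, one to the left and one to the right of all the $\beta$-strands. Let $\beta_0$ be the belt circle of the tube. Let $\alpha_0$ run once through the tube and return horizontally, crossing each $\beta$-strand once. This is a stabilization followed by slides of the $\beta$-strands over $\beta_0$.

Next slide the $\alpha$-strands over $\alpha_0$, from top to bottom, so that they run through the tube. The intersection points in the modified part are now:

- the point $\alpha_0\cap\beta_0$;
- one point of $\beta_0$ on each $\alpha$-strand;
- one point of $\alpha_0$ on each $\beta$-strand.

A generator of the new diagram contains either the first point, or one point of each of the other two kinds. These two cases correspond bijectively to old generators with no point in $E$ and with exactly one point in $E$.

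Finally, cutting the modified part along $\alpha_0\cup\beta_0$ leaves an annulus. Each remaining arc crosses this annulus from one boundary circle to the other. Every region therefore reaches $\partial E'$, and the diagram is full. ∎

### 6.3. Proof of Theorem 1.2.1

By Lemma 6.1.2(1), Proposition 6.2.1 and Theorem 2.3.1(2), we have $d=\widehat\partial$. Hence
$$\Phi:(\widehat{CF},\widehat\partial)\to(ECC(X),\partial)$$
is a chain homotopy equivalence, with $\Phi(\mathbf c)=\varnothing$. By (2.3.1) and Proposition 5.1.1, it restricts to an equivalence between the summand of $\mathfrak s_\xi+PD(A)$ and the summand of orbit sets in the class $A$.

By Lemma 4.1.1 and Theorem 2.1.1, there are isomorphisms
$$ECH(X,A)\simeq ECH(M(1),\xi,A)\simeq\widehat{ECH}(M,\xi,A),$$
which for $A=0$ carry $[\varnothing]$ to the ECH contact invariant. Since $\mathbf c$ represents the Heegaard Floer contact invariant, their composition with $\Phi_*$ is the required isomorphism. ∎
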